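# Ferromagnetism of Doped, Diluted Magnetic Semiconductors with Quantum Spins – a Proof of Polaron Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study randomly placed spin-1/2 donors coupled antiferromagnetically to quantum Mn spins by an exchange that decays exponentially with distance. At low donor density we prove that this system is spontaneously magnetized at positive temperature. As the donor density tends to zero, the magnetization converges to the volume fraction of the infinite cluster of overlapping spheres. This determines the leading exponent of the Curie temperature. The result holds for every Mn spin and every fixed Mn density, with no classical approximation and no cutoff on the exchange.

## 1. Introduction

A II-VI semiconductor containing a little Mn and still fewer shallow donors is a magnet whose couplings cover many decades. Each donor binds an electron in an orbit of radius $a_B$. The electron spins $\mathbf s_i$ and the Mn spins $\mathbf S_j$ interact through

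$$\mathcal H=\sum_{i,j}J(\mathbf r_i,\mathbf R_j)\,\mathbf s_i\cdot\mathbf S_j ,\qquad J(\mathbf r,\mathbf R)=J_0e^{-2|\mathbf r-\mathbf R|/a_B},\quad J_0>0 .\tag{1}$$

At temperature $T$ an electron polarizes the Mn spins out to a distance of about $(a_B/2)\ln(J_0/T)$. Overlapping polarons favor parallel moments [2], so order is expected once they percolate.

Bhatt and Wan [1,3] simulated Eq. (1) with up to 2048 Mn spins, treated as classical vectors or as 12-state variables. They found a ferromagnet that saturates only far below its Curie temperature $T_c$, and they concluded that quantum effects matter in the ordered phase. Kaminski and Das Sarma [4], following work on dilute alloys [5], turned the percolation picture into formulas. They predicted $\ln(J_0/T_c)\simeq0.86/(a_Bn_d^{1/3})$ at donor density $n_d$, and a magnetization proportional to the volume of the infinite cluster. Their argument is heuristic and treats the polaron moment as classical.

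To our knowledge it has not been proved that the quantum model orders at any positive temperature. Reflection positivity [6] does not apply to random positions. Order in Poisson environments is known for classical XY spins [7]. The closest quantum result is the recent proof by OpenAI that the nearest-neighbor ferromagnet on $\mathbb Z^d$, $d\ge3$, is magnetized at low temperature [8].

We prove that the quantum model orders, and that both predictions of Ref. [4] are exact to leading order at low donor density. From Ref. [8] we take the strategy of pinning loops, the use of stable polynomials and of a determinant identity, and a downward induction over sparse sets. Three further ingredients are needed here:

- a fluctuation bound that requires only a positive mean polarization (Lemma 1);
- a chain of Mn shells that connects the different energy scales of a polaron (Lemma 5);
- a proof that quantum fluctuations do not screen the donor spin (Lemma 7).

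## 2. Quantum Heisenberg Model

Donors and Mn ions form independent Poisson processes in $\mathbb R^3$ with densities $n_d$ and $n_{\rm Mn}$. The donors have spin 1/2. The Mn spin $S\ge1/2$ is arbitrary, the physical value being 5/2. With $\beta=1/T$ and cubes $V$, let

$$\mathcal P(h_0)=\lim_{|V|\to\infty}|V|^{-1}\,\overline{\ln{\rm Tr}\exp\Big[-\beta\Big(\mathcal H_V-h_0\sum_jS_j^z\Big)\Big]},$$

where the bar averages over positions. The limit exists because cutting the couplings across a surface changes the averaged logarithm by at most a multiple of its area. The function $\mathcal P$ is convex. The spontaneous Mn magnetization, as a fraction of saturation, and the Curie temperature are

$$M(T)=\frac{\mathcal P'(0+)}{\beta S n_{\rm Mn}},\qquad T_c=\sup\{T:M(T)>0\}.$$

Place balls of radius $\rho$ on a Poisson process of unit density. Let $\theta(\rho)$ be the volume fraction of the unbounded component and $\rho_c$ the critical radius. The function $\theta$ is continuous for $\rho\neq\rho_c$, and for $\rho<\rho_c$ a component contains a finite mean number of balls [9]. Numerically $2\rho_c\approx0.868$ [10].

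The large parameter is $L=1/(a_Bn_d^{1/3})$.

**Theorem.** *Fix $S$ and $n_{\rm Mn}a_B^3>0$. Let $\epsilon>0$ and $0<\rho\ne\rho_c$, and put $T_\rho=J_0e^{-2L\rho}$. For all sufficiently large $L$:*

1. *$M(T)\ge\theta(\rho)-\epsilon$ for all $T\le T_\rho$.*
2. *$M(T)\le\theta(\rho)+\epsilon$ for all $T\ge T_\rho$.*
3. *If $\rho<\rho_c$, then $M(T)=0$ for all $T\ge T_\rho$.*

*In particular, as $n_da_B^3\to0$,*

$$M(T_\rho)\to\theta(\rho),\qquad T_c=J_0\exp\Big[-\frac{2\rho_c+o(1)}{a_Bn_d^{1/3}}\Big].\tag{2}$$

From now on the unit of length is $n_d^{-1/3}$, and $J_0=2$. The Mn density is then a fixed multiple of $L^3$.

## 3. Loop Model

### 3.1. Loops and pins

Write each Mn spin as the symmetric part of $2S$ spins 1/2, called *slots*. Every slot and every donor has a time line, a circle of length $\beta$. We place three kinds of independent random objects on these lines, with joint law $\mathsf P$ and expectation $\mathsf E$:

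- *Bars* join donor $i$ to slot $k$ at the Poisson rate $g_{ik}=e^{-2L|\mathbf r_i-\mathbf R_k|}$.
- At time zero, the *seam*, the slots of each Mn ion are permuted uniformly.
- *Pins* fall on the lines with a Poisson intensity $h(y)\ge0$.

Loops run upward on slot lines and downward on donor lines, and they cross over at every bar. The lower side of a bar at time $s$ leads from $(k,s-)$ to $(i,s-)$. Its upper side leads from $(i,s+)$ to $(k,s+)$. Within a time window shorter than $\beta$ we always follow slot lines through the seam, which does not change their rates.

Let $\ell$ be the number of loops without pins and $K$ their union. Let $U$ be the union of the pinned loops. Define

$$Z_h=\mathsf E\,2^\ell,\qquad P_h=2^\ell\,\mathsf P/Z_h .$$

Color the pinned loops up, and each other loop up or down by a fair coin. Since $\frac14-\mathbf s_i\cdot\mathbf s_k$ projects on the singlet, the standard loop expansion [11] applies to Eq. (1). For $h=h_0$ on slot lines and $h=0$ on donor lines it gives

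$$\langle S_j^z\rangle=S\,P_h\big((k,0)\in U\big)\quad\text{for any slot $k$ of ion $j$}.\tag{3}$$

Adding a bar merges two loops or splits one, so it multiplies $2^\ell$ by $\frac12$, 1 or 2. Adding a pin multiplies $2^\ell$ by $\frac12$ if the pin falls in $K$, and by 1 otherwise.

By the Mecke formula [12], the mean of a sum over bars or pins equals an integral over an inserted one, weighted by its rate and by this factor. We call this *insertion*. It implies that the bars are stochastically dominated by Poisson bars of rate $2g$ [13]. It also implies that, given the earlier bars on a donor line, the next bar to slot $k$ arrives at a rate between $g_{ik}/2$ and $2g_{ik}$.

### 3.2. A fluctuation bound

Add a second family $\mathcal T$ of pins, the *test pins*, with intensity $\lambda$. In the resulting law $P_{h+\lambda}$, let $F(y)$ be the probability that $y\in U$ and that the first pin after $y$ on its loop is a test pin.

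**Lemma 1.** *The variable $X=\int\lambda(y)\mathbf 1\{y\text{ is down}\}\,dy$ satisfies*

$$\ln E_he^X\le\int\lambda(y)\Big[\tfrac12P_{h+\lambda}(y\in K)+F(y)\Big]dy .\tag{4}$$

*Proof.* Let $\mathcal N$ count the test pins whose next pin is an old pin. Then $\mathcal N=0$ exactly when no loop carries both kinds. In that case there are $2^\ell$ colorings with all old pins up and all test pins down, and otherwise there are none. Averaging over the test pins gives

$$Z_{h+\lambda}P_{h+\lambda}(\mathcal N=0)=Z_h\,e^{-\int\lambda}\,E_he^X .\tag{5}$$

The function $Z_{h+s\lambda}=Z_hE_he^{-sX}$ is log-convex in $s$. Hence

$$\ln(Z_{h+\lambda}/Z_h)\le-E_{h+\lambda}X=-\tfrac12\int\lambda\,P_{h+\lambda}(y\in K).$$

Insertion of a test pin gives $E_{h+\lambda}\mathcal N=\int\lambda\,[P_{h+\lambda}(y\in U)-F(y)]$. So Eq. (4) follows from Eq. (5) once we show that

$$P_{h+\lambda}(\mathcal N=0)\le\exp(-E_{h+\lambda}\mathcal N).\tag{6}$$

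A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Products, derivatives, identification of variables and real substitutions preserve stability unless they give zero. A stable multi-affine polynomial also remains stable when it is averaged over a transposition applied with any probability, or over all permutations of some of its variables [14].

Replace the Poisson processes by Bernoulli variables on a fine grid, and cut the lines into directed segments at the grid points and the seam. A possible bar is a junction with two incoming and two outgoing segments, whose connections are exchanged with some probability. A possible pin is a junction of the same type between the line and a small auxiliary loop consisting of one segment. The pin is present when the line passes through that segment.

Let $\sigma(a)$ be the successor of segment $a$. The polynomial $\mathsf E\prod_a(x_a+y_{\sigma(a)})$ is a product over independent junctions, so it is stable.

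Eliminate an ordinary segment $a$ by setting $x_a=y_a=t$ and taking the coefficient of $t$. This joins its predecessor to its successor, or gives a factor 2 if $a$ is its own successor. After all ordinary segments are eliminated, we have the stable polynomial $\mathsf E[2^\ell\prod_a(x_a+y_{\sigma(a)})]$. Now $a$ runs over auxiliary segments, and $\sigma(a)$ is the next one on the loop.

For old pins, differentiate in $x_a$ and set $y_a=z$. For test pins, set $x_a=0$ and $y_a=1$. The result $\mathsf E[2^\ell z^{\mathcal N}]$ has only real zeros. Thus $\mathcal N$ is distributed as a sum of independent Bernoulli variables, and Eq. (6) holds on the grid. Dominated convergence removes the grid. ∎

### 3.3. A random walk on the pinned loops

In this subsection $\mathcal T$ may also be a single extra pin at a prescribed point. The configurations are again weighted by $2^\ell$, and $F$ is defined as before.

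Record the pins, the seam, and the unpinned loops together with all bars that they touch. For $y\in U$, let $f(y)$ be the conditional probability, given this record, that the next pin after $y$ is in $\mathcal T$. Then $F(y)=E[\mathbf 1_U(y)f(y)]$.

**Lemma 2.** *Let a walker move along the directed lines of $U$, following the seam and the recorded bars. Let it also jump between $i$ and $k$ at rate $g_{ik}$ whenever both lines are in $U$. Then $f(y)$ is the probability that the first pin met by the walker started at $y$ is in $\mathcal T$.*

*Proof.* Given the record, the remaining bars are Poisson on the set where both ends lie in $U$, conditioned on the event $\mathcal G$ that every loop in $U$ has a pin.

Discretize as above. Let $\Pi$ be the successor matrix of the segments of $U$, and $D$ the set of segments without pins. Then $\det(I-\Pi_{DD})=\mathbf 1_{\mathcal G}$.

Replace column $y$ of $I-\Pi_{DD}$ by $\Pi_{D\mathcal T}\mathbf 1$. Off $\mathcal G$ the new determinant vanishes, because the rows of an unpinned loop sum to zero. On $\mathcal G$, by Cramer's rule, it is the indicator that the next pin after $y$ is in $\mathcal T$.

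Each bar changes $\Pi$ by a matrix of rank one, so both determinants are affine in each Bernoulli variable. Their means are therefore obtained by replacing $\Pi$ with its mean, as in Refs. [8,15]. That mean is the transition matrix of the walker. By Cramer's rule again, the ratio of the two means is the walker's hitting probability. Now let the mesh tend to zero. ∎

It follows that $f$ is continuous through the seam and the recorded bars. Along the direction of motion it obeys

$$\dot f(y)=\sum_{y'}g_{yy'}\,[f(y)-f(y')],\tag{7}$$

where $y'$ runs over the points of $U$ at the same time as $y$. Just before a pin, $f=1$ if the pin is in $\mathcal T$, and $f=0$ otherwise.

Give each slot line $l$ the energy

$$\mathcal E_l=\sum_ig_{il}\int\mathbf 1_U(l,s)\mathbf 1_U(i,s)\,[f(l,s)-f(i,s)]^2ds+\sum_{\text{pins }y\text{ on }l}\big[f(y+)^2+\mathbf 1_{y\in\mathcal T}\big].$$

Multiply Eq. (7) by $2f$ and integrate over $U$. Twice the sum of the integrals in the $\mathcal E_l$, plus the sum of $f(y+)^2$ over all pins, equals $|\mathcal T|$. Hence

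$$\sum_l\mathcal E_l\le2|\mathcal T|.\tag{8}$$

## 4. Polaron Network

Fix $\rho_c<R<\rho$ and let $\beta\ge1/T_\rho$. We choose in turn a large length $B$, a small number $\eta$, a small number $u$, and a large $L$. Constants $C,c$ may depend on the earlier choices. They do not depend on $L$, $\beta$, the volume, the field or the positions.

### 4.1. Good blocks

Tile space with cubes of side $B\ge20R$, called *blocks*. For a block $Q$, let $Q^+$ and $Q^{++}$ be the concentric cubes of sides $3B$ and $5B$. Join two donors if their distance is less than $2R$. Our first requirement is:

**(a)** $Q$ contains a cluster of diameter at least $B/2$, and $Q^+$ contains exactly one such cluster, $\mathcal C_Q$.

Since $R>\rho_c$, the probability of (a) tends to one as $B\to\infty$ [16]. If two blocks with a common face satisfy (a), their clusters share a donor. Also, $\mathcal C_Q$ contains every donor of the infinite cluster within distance $R$ of $Q$.

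Follow each edge of $\mathcal C_Q$, as a straight segment, through the Voronoi cells of the donors. Almost surely, consecutive cells $i,i'$ meet at a point whose distance from both is some $r<R$ and whose distance from all other donors is larger. Move this point slightly within the common face, so that it is off the line through $i$ and $i'$. We call $(i,i',r)$ a *link* of level $\lfloor Lr\rfloor$. These links and their donors form the *network* of $Q$. It is connected and contains $\mathcal C_Q$.

*Shell* $m$ of a donor is the region at distance in $[m/L,(m+1)/L)$ from it. Put $m_0=\lfloor\eta L\rfloor$, and let $m_i$ be the highest level of a link at $i$. There are two kinds of *groups* of level $m$:

- For $m_0\le m<m_i$, the shell group $G_{i,m}$ consists of the slots in shell $m$ of $i$.
- For a link of level $m$, the link group consists of the slots in shell $m$ of both its donors.

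In both cases we keep only slots whose distance from every other donor exceeds $m/L+\eta$. For large $L$, distinct groups are disjoint.

The block is *good* if it satisfies (a) and the following conditions.

**(b)** The network has at most $1/\eta$ donors and links. Each of its donors is at least $4\eta$ from every other donor.

**(c)** Each shell group has at least $\eta^3L^2$ slots, and each link group at least $\eta L$. For a network donor, each shell with $m_0\le m\le2m_0$ has at most $L^2$ slots.

**(d)** Each network donor $i$ has three slots with $g_{ik}\ge\eta$. The sum of $g_{ik}$ over the slots within distance $R$ is at most $1/\eta$.

**(e)** $Y_Q=\sum_{\rm donors}e^{-{\rm dist}(\cdot,Q)}+L^{-3}\sum_{\rm slots}e^{-{\rm dist}(\cdot,Q)}\le1/\eta$.

**Lemma 3.** *Given $p_0>0$, one can choose $B$ and then $\eta$ so that the following holds for all large $L$. For any finite set $\mathcal X$ of blocks, the probability that none of them is good is at most $p_0^{|\mathcal X|}$.*

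*Proof.* Fix donors satisfying (a). The network is finite and independent of $\eta$ and $L$, so (b) holds for small $\eta$.

At a link point the two distance functions have independent gradients. The link group therefore occupies a volume of at least $c'L^{-2}$.

Near the link point, the sphere of radius $r$ about $i$ has points strictly inside the Voronoi cell of $i$. Take a thin cone from $i$ toward such a point. Up to slightly beyond radius $r$, its points are nearer to $i$ than to any other donor by a fixed margin. Each shell group therefore occupies a volume of at least $c'\eta^2/L$.

Here $c'$ depends only on the donors. Poisson tail bounds then give (c) with probability tending to one, for small $\eta$ and $L\to\infty$. On the scale $1/L$ the Mn density is independent of $L$, so (d) fails with a probability that tends to zero with $\eta$, uniformly in large $L$.

Conditions (a)–(d) depend only on the points in $Q^{++}$. Any $\mathcal X$ contains at least $|\mathcal X|/125$ blocks for which they are independent. For (e), the Poisson exponential formula bounds the mean of $\exp\sum_{Q\in\mathcal X}Y_Q$ by $e^{C'|\mathcal X|}$, with $C'$ independent of $\eta$ and $L$. So (e) fails throughout $\mathcal X$ with probability at most $e^{(C'-1/\eta)|\mathcal X|}$.

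If no block of $\mathcal X$ is good, one of these two kinds of failure occurs on at least half of $\mathcal X$. Summing over subsets proves the lemma. ∎

Call a slot *tame* for a good block if it meets two conditions. Its nearest donor is at a distance $r\in[m_0/L,R+1/L]$. There are at most two donors within distance $r+\eta/2$ of it, and they belong to the network. All slots in groups are tame. By (e), the remaining donors contribute at most $Ce^{-\eta L}e^{-2Lr}$ to the total bar rate of a tame slot. That total is therefore at most $3e^{-2Lr}$.

We organize the blocks by a standard hierarchy of good boxes; compare Ref. [17]. Put $b=2000$. Blocks are boxes of order 0, and a box of order $k$ is a cube made of $b^3$ *children* of order $k-1$. The sample $V$ is one box of order $N$, with a collar of width $2B$.

A block is *defective* if it is not good. A larger box is defective if it has at least two defective children. A box is *regular* if neither it nor any box containing it is defective.

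A set of blocks is *sparse* if every box of order $k$ contains at most $2^k$ of its members. A defective box of order $k$ contains a sparse set of $2^k$ defective blocks, obtained by choosing two defective children at each stage. There are at most $b^{6(2^k-1)}$ such choices. Thus, for small $p_0$,

$$\Pr(\text{a given block is not regular})\le\sum_{k\ge0}b^{6(2^k-1)}p_0^{2^k}\le2p_0 .\tag{9}$$

For the rest of this section the positions are fixed.

### 4.2. Cells and flaws

Put $\tau_m=\delta e^{2m}$, where $\delta\in[1/2000,1/1000]$ is chosen so that $\tau=\tau_{m_0}$ divides $\beta$. The multiples of $\tau$ are called *anchors*. At an anchor $t$, a regular block has at most $CL$ *cells*:

- a donor cell $\{i\}\times[t,t+\tau_m]$ for each network donor $i$ and each $m_0\le m\le m_i$;
- a group cell $G\times[t,t+\tau_{m+1}]$ for each group $G$ of level $m$.

A cell $c$ is *deficient* if $U$ fills less than a fraction $u_c$ of it. Here $u_c=u\le1/4$ for donor cells and $u_c=1/2$ for group cells. A group cell is *crowded* if more than a quarter of its lines carry a bar.

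A regular block is *flawed* at $t$ if one of its cells is deficient or crowded. A larger regular box is flawed if it has at least two flawed children. A regular box that is not flawed is *sound*. A sound box has at most two children that are not sound.

In a sound block, at least a quarter of the lines of each group are *intact*, meaning that they lie in $U$ and carry no bar throughout their cell.

Let $\lambda_c=\sqrt L\,\mathbf 1_c/|c|$, where $|c|$ is the total line length of $c$. A field is *admissible* if it has the form $h=h_0+\sum_cq_c\lambda_c$. Here $h_0>0$ acts on all slot lines, the $q_c$ are nonnegative integers, and the sum runs over all cells at all anchors.

**Proposition 4.** *For suitable $u$, large $L$, and $N\ge N_0(L,h_0)$, every admissible $h$ has the following property.*

**(A)** *Let $\mathcal X$ be a sparse set of regular blocks, and choose one cell $c_x$ of each $x\in\mathcal X$, all at the same anchor. Then*

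$$P_h(\text{every }c_x\text{ is deficient})\le2e^{-u\sqrt L\,|\mathcal X|/4}.$$

We first derive consequences of (A). They will then be used to prove it by induction.

Under the dominating Poisson bars, a line in a group cell carries a bar with probability at most $6\delta e^2<1/20$. A group cell is therefore crowded with probability at most $e^{-cL}$, independently for distinct groups. Each group belongs to at most 125 blocks.

If all blocks of a sparse $\mathcal X$ are flawed, at least half of them have the same kind of flaw. Summing over that subset and over the choice of cells, (A) gives

$$P_h(\text{all blocks of }\mathcal X\text{ are flawed at }t)\le p^{|\mathcal X|},\qquad p=e^{-L^{1/3}}.\tag{10}$$

The count used in Eq. (9) then shows that

$$P_h(\text{a given regular block, or a box containing it, is flawed at }t)\le2p .\tag{11}$$

One extra pin raises probabilities by at most a factor 2, and it can only enlarge $U$. So Eq. (11) holds with $4p$ in its presence.

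### 4.3. Return to the test pins

We treat two tests together.

- **Test I.** The set $\mathcal X$ and the cells $c_x$ are as in (A). The test pins have intensity $\lambda=\sum_x\lambda_{c_x}$, and (A) holds for $h+\lambda$.
- **Test II.** The set $\mathcal X$ is one regular block, $\mathcal T$ is one extra pin, and (A) holds for $h$.

In both cases $E|\mathcal T|\le\sqrt L\,|\mathcal X|$.

**Lemma 5.** *For each $x\in\mathcal X$ choose a network donor $i_x$ and an anchor $t_x$. If $N\ge N_0(L,h_0)$, then*

$$\sum_{x\in\mathcal X}\frac1\tau\int_{t_x}^{t_x+\tau}F(i_x,s)\,ds\le CL^{-1/4}|\mathcal X| .\tag{12}$$

*Proof.* Fix an anchor $t$ and a sound block. Let $a_{i,m}$ be the average of $f$ over the part of the donor cell $(i,m)$ that lies in $U$.

*Within a group.* Let $l$ be an intact line of a group of level $m$, and let $\mathcal E'_l$ be its energy inside the cell. Its total bar rate times the duration of the cell is at most one. By Eq. (7) and Cauchy–Schwarz, the continuous variation of $f$ along it is at most $\mathcal E_l'^{1/2}$.

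We must also allow for pins. If the line has a test pin in the cell, then $\mathcal E'_l\ge1$. If it has only old pins, every point is joined by a pin-free stretch to a value $0$ or to a value $f(y+)\le\mathcal E_l'^{1/2}$. In all cases the oscillation of $f$ on the line is at most $2\mathcal E_l'^{1/2}$.

Let $i$ be a donor of the group and $m'\in\{m,m+1\}$. The donor cell $(i,m')$ is not deficient, and $g_{il}u\tau_{m'}\ge u\delta e^{-2}$. Hence, for all times $s$ in the group cell,

$$|a_{i,m'}-f(l,s)|\le C\mathcal E_l'^{1/2}.\tag{13}$$

Average this over the intact lines. A shell group then gives a bound on $|a_{i,m}-a_{i,m+1}|$, and a link group gives a bound on $|a_{i,m}-a_{i',m}|$. In each case the bound is $C(\sum_{l\in G}\mathcal E_l/|G|)^{1/2}$.

*Within a block.* Any two pairs $(i,m_0)$ and $(i',m_0)$ are joined by a chain of distinct groups that climbs shells, crosses links and descends again. By (b) and (c), the sum of $1/|G|$ along the chain is at most $C/L$.

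Let $\mathcal E(x)$ be the energy of the slots in $x^{++}$. For a box, let $\mathcal E$ be the sum over its blocks. By Eq. (8), the total over all blocks is at most $250|\mathcal T|$. Cauchy–Schwarz along the chain gives

$$|a_{i,m_0}-a_{i',m_0}|^2\le C\,\mathcal E(x)/L .\tag{14}$$

*Between boxes.* Give each sound block the value $\phi=a_{i,m_0}$ of one of its donors. Give each larger sound box a median of the values of its sound children. We claim that sound boxes $Q,\tilde Q$ of order $k$ with a common face satisfy

$$|\phi_Q-\phi_{\tilde Q}|^2\le CL^{-1}8^{-k}\,[\mathcal E(Q)+\mathcal E(\tilde Q)].\tag{15}$$

For $k=0$ this follows from Eq. (14), because the two networks share a donor.

For $k\ge1$, suppose that $\phi_Q\ge\phi_{\tilde Q}$. There are at least $b^6/5$ pairs consisting of a sound child of $Q$ with value at least $\phi_Q$ and a sound child of $\tilde Q$ with value at most $\phi_{\tilde Q}$. Join each pair by a path of at most $4b$ steps, changing one coordinate after another.

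Each step is used by at most $b^4$ paths, and each child by at most $3b^4$. At most four children are unsound, so at least $b^6/6$ paths avoid them. Cauchy–Schwarz along these paths gives

$$|\phi_Q-\phi_{\tilde Q}|^2\le\frac{24}b\sum(\Delta\phi)^2,$$

where the sum is over adjacent sound children. Each child has at most six neighbors, and $144/b<1/8$. This proves Eq. (15) by induction.

The sound children of a sound box form a connected set. So Eq. (15) also bounds the difference between a child and its parent, with a larger constant. Let $Q_k(x)$ be the box of order $k$ containing $x$. If all these boxes are sound, then

$$a_{i_x,m_0}\le\phi_{\rm top}+CL^{-1/2}\sum_{k=0}^N8^{-k/2}\,\mathcal E(Q_k(x))^{1/2}.\tag{16}$$

*The top box.* If the top box is sound, at least $W=(b^3/3)^N$ sound blocks have values at least $\phi_{\rm top}$. Integrate Eq. (13) over time for one intact line in each of them, and average. This gives

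$$\phi_{\rm top}\le\frac CW\int_{\rm slots}\mathbf 1_Uf+C\,(|\mathcal T|/W)^{1/2}.$$

At most $|\mathcal T|$ old pins are followed by a test pin. Insertion of an old pin therefore gives $h_0\int_{\rm slots}F\le E|\mathcal T|\le2^N\sqrt L$. Hence the mean of $\phi_{\rm top}$ on this event is below $1/L$ for $N\ge N_0(L,h_0)$.

*The sum over $\mathcal X$.* The energies do not depend on the anchor, and sparseness gives

$$\sum_x\mathcal E(Q_k(x))^{1/2}\le(250\cdot2^k|\mathcal X||\mathcal T|)^{1/2}.$$

Apply Eq. (16) at the anchor $t_x$ for each $x$, sum, and take expectations. Where some $Q_k(x)$ is flawed, use $f\le1$ and Eq. (11). The result is at most $C|\mathcal X|(L^{-1/4}+L^{-1}+p)$. ∎

### 4.4. Polarization of single spins

**Lemma 6.** *For each $x\in\mathcal X$ choose a point $y_x$ on a tame slot line. In Test II let it be the extra pin. Then*

$$\sum_xF(y_x)\le\epsilon_L|\mathcal X|,\qquad\epsilon_L=C\big(L^{-u/4}+L^{-1/4}\ln L\big).\tag{17}$$

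*If (A) holds for $h$, every point $y$ on a tame slot line of a regular block satisfies $P_h(y\in K)\le2\epsilon_L$.*

*Proof.* Let $y=(l,s)$, and let $i$ be the donor nearest to $l$. Consider the window $I=(s,s+w]$ with $w=(\ln L)/g_{il}<\beta$. Start the walker of Lemma 2 at $y$ and stop it at the first of four events.

1. *It meets a pin.* Only test pins contribute to $f$. Their mean number on the line in $I$ is at most $CL^{-1/2}$ in Test I, and zero in Test II.

2. *It reaches the end of $I$.* This has probability at most $\exp(-g_{il}|U_i\cap I|)$, where $U_i$ is the set of times at which donor $i$ is in $U$. Donor cells of level $m_0$ contained in $I$ cover at least half of $I$. By Markov's inequality, at least half of them are not deficient, except with probability $Cp$. The mean contribution is therefore at most $L^{-u/4}+Cp$.

3. *It jumps to a donor.* The mean contribution is at most $\sum_{i'}g_{i'l}\int_IF(i',t)\,dt$.

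4. *It meets a recorded bar.* The mean contribution is at most the mean number of bars on $l$ in $I$ whose upper side is in $K$ and whose lower side leads to a test pin. Removing such a bar does not change the path from the donor to that pin. By insertion, the contribution is at most twice the bound in item 3.

In items 3 and 4, the donors other than the nearest one or two contribute at most $Ce^{-\eta L}\ln L$. For the nearest ones, cover $I$ by anchor windows and average Eq. (12) over those anchors. This proves Eq. (17).

Finally, pin the point $y$. If its loop was unpinned, the weight is halved and the next pin after $y$ is $y$ itself. The normalization does not increase. Hence $P_h(y\in K)\le2F(y)$ in Test II. ∎

The donor needs a different argument. It spends a finite fraction of the time on short unpinned loops, at any temperature.

**Lemma 7.** *There is a constant $u\in(0,1/4]$, depending only on $\eta$, with the following property for large $L$. If (A) holds for $h$, every point $y=(i,t)$ on a network donor of a regular block satisfies $P_h(y\in U)\ge2u$.*

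*Proof.* Call a slot *inner* if its distance from $i$ is less than $m_0/L$, and *outer* otherwise. An *outer bar* joins $i$ to an outer slot. Put

$$\Lambda=\sum_kg_{ik},\qquad\pi_k=g_{ik}/\Lambda,\qquad\Lambda_{\rm out}=\pi_{\rm out}\Lambda=\sum_{k\ {\rm outer}}g_{ik}.$$

By (c)–(e), there are at most $CL^3$ inner slots, and

$$e^{-2m_0-2}\le\Lambda_{\rm out}\le2L^2e^{-2m_0},\qquad1-\pi_k-\pi_{k'}\ge\eta^2/2\quad\text{for all }k,k'.$$

We work in the time range $[t-t_1,t+t_1]$, where $t_1=L^4e^{2m_0}$. By (b) and (e), with probability $1-o(1)$ no inner slot has a bar to another donor in this range.

*Step 1: the loop through $y$ reaches an outer bar.* Label each bar on the donor line by its slot. Given the past, the next label is $k$ with probability between $\pi_k/4$ and $4\pi_k$, and the mean waiting time is at most $2/\Lambda$. For the estimates in this step, continue the sequence after $t+t_1$ with independent Poisson bars.

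With probability at least $\eta^2/8-o(1)$, the last bar before $t$ lies in the range and its label differs from that of the first bar after $t$. Call these labels $v_0$ and $z_0$. From $y$ the loop descends to the earlier bar and climbs slot $v_0$.

After $n$ further bars, let $v_n$ be the slot that the loop is climbing and $z_n\ne v_n$ the latest label. If the next label is $v_n$, the loop crosses to the donor, descends to the preceding bar and climbs $z_n$. So $v$ and $z$ are exchanged. Any other label simply replaces $z$. This rule holds until the first step $\zeta$ at which $v$ is outer, and the loop cannot close before then.

We bound $E\zeta$ by counting three patterns of two consecutive labels after a step $n<\zeta$.

- An outer label followed by $v_n$ forces $\zeta=n+2$. Its conditional probability is at least $\pi_{\rm out}\pi_{v_n}/16$. Hence $E\sum_{n<\zeta}\pi_{v_n}\le16/\pi_{\rm out}$.
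- An *arrival* at an inner slot $k\neq v_n$ is the pattern $(k,v_n)$. Its conditional probability is at most $16\pi_k\pi_{v_n}$. So the mean number of arrivals at $k$ is at most $256\pi_k/\pi_{\rm out}$.
- A *departure* from $k=v_n$ is a pattern $(k,k')$ with $k'\notin\{k,z_n\}$. Its conditional probability is at least $\eta^2\pi_k/32$. Afterwards neither $v$ nor $z$ equals $k$, so an arrival must precede the next departure from $k$.

Therefore

$$\frac{\eta^2\pi_k}{32}\,E\,\#\{n<\zeta:v_n=k\}\le1+\frac{256\,\pi_k}{\pi_{\rm out}} .$$

For inner $k$ we have $\pi_k\ge e^{-2m_0}/\Lambda$. Summing over inner slots gives $E\zeta\le CL^3\Lambda e^{2m_0}$. The mean elapsed time is at most $CL^3e^{2m_0}=o(t_1)$.

Thus, with probability at least $\eta^2/8-o(1)$, the loop from $y$ meets an outer bar on the donor line without leaving the time range.

*Step 2: the loop spends enough time on the donor.* Put $d=\eta^2/(64\Lambda_{\rm out})$. By insertion, the probability that the first outer bar is met on the donor line, after less than a time $d$ on that line, is at most $2\Lambda_{\rm out}d=\eta^2/32$.

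Let $\mathcal A$ be the event that the loop from $y$ spends a time $d$ on the donor, within the range, before it meets any outer bar. Then $P_h(\mathcal A)\ge\eta^2/16$ for large $L$.

*Step 3: joining the loop to $U$.* Let $\mathcal B$ be the event that, at every time in the range, at least a quarter of the lines of $G=G_{i,m_0}$ are in $U$. The range meets at most $CL^4$ anchor windows, so Eq. (10) gives $P_h(\mathcal B)=1-o(1)$.

On $\mathcal A\cap\mathcal B\cap\{y\in K\}$, insert a bar between that initial donor portion of the loop and a line of $G$ that is in $U$. The total rate of such insertions is at least

$$d\,\frac{|G|}4\,e^{-2m_0-2}\ge c_1=\frac{\eta^5}{512\,e^2}.$$

The insertion halves the weight and puts $y$ in $U$. The new bar is identified uniquely as the first outer bar met from $y$. Consequently

$$P_h(y\in U)\ge\frac{c_1}2\Big[\frac{\eta^2}{16}-o(1)-P_h(y\in U)\Big].$$

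The lemma follows with $u=c_1\eta^2/200$. ∎

### 4.5. Proof of Proposition 4

A deficient cell has at least half of its length in $K$. Given the bars and the seam, sum over the possible sets of unpinned loops. Since $Z_h\ge1$, this gives

$$P_h(c\text{ is deficient})\le\mathsf E\big[4^{\#\,\rm loops}\big]\,e^{-q_c\sqrt L/2}.$$

The expectation is finite, and $|\mathcal X|\le2^N$. So there is an integer $q_*$ such that the inequality in (A) holds whenever one of the chosen cells has $q_c\ge q_*$.

We use downward induction on $\sum_c\min(q_c,q_*)$, which takes finitely many values. At its maximum, (A) holds by the preceding remark.

Otherwise, consider cells $c_x$ that all have $q_{c_x}<q_*$, and put $\lambda=\sum_x\lambda_{c_x}$. By induction, (A) holds for $h+\lambda$. For large $L$, Lemmas 6 and 7 give

$$P_{h+\lambda}(y\in K)\le1-u_{c_x}-u\qquad\text{for }y\in c_x .$$

Average Eq. (12) over the anchors covering each donor cell, and Eq. (17) over the points of each group cell. This gives $\int\lambda F\le C\epsilon_L\sqrt L\,|\mathcal X|$.

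If every $c_x$ is deficient, then $\int\lambda\mathbf 1_K\ge\sqrt L\sum_x(1-u_{c_x})$. By the symmetry of the coloring, $X\ge\frac12\int\lambda\mathbf 1_K$ with conditional probability at least $1/2$. Lemma 1 and Markov's inequality therefore give

$$P_h(\text{every }c_x\text{ is deficient})\le2\exp\Big[-\Big(\frac u2-C\epsilon_L\Big)\sqrt L\,|\mathcal X|\Big].$$

For large $L$ we have $C\epsilon_L\le u/4$, and this is (A). ∎

## 5. Results for the Magnetization

By convexity of $\mathcal P$ and Eq. (3), $M$ is the mean fraction of slots in $U$, with the volume sent to infinity first and $h_0$ to zero afterwards. Either the upper or the lower volume limit may be used.

### 5.1. Lower bound

For $\rho<\rho_c$, part 1 of the Theorem is trivial. Otherwise choose $R\in(\rho_c,\rho)$ with $\theta(R)>\theta(\rho)-\epsilon/4$.

A fraction $\theta(R)$ of the Mn ions lie in the unbounded component of balls of radius $R$. If such an ion is in a good block, its nearest donor belongs to the network of that block. Its slots are then tame, unless that donor is closer than $\eta$, or the second nearest donor is less than $\eta/2$ farther away. The fraction of ions with either property tends to zero with $\eta$.

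By Eq. (9) and Cauchy–Schwarz, the mean fraction of ions in irregular blocks is at most $2\sqrt{p_0}$. So for suitable $p_0$, $B$ and $\eta$, a mean fraction of at least $\theta(\rho)-\epsilon/2$ of the slots are tame in regular blocks. The collar is negligible as $N\to\infty$.

Proposition 4 applies to the physical field $h=h_0$. By Lemma 6, each of these slots is in $U$ with probability at least $1-2\epsilon_L$. This holds for all $h_0>0$, all $T\le T_\rho$ and all large $N$. Part 1 follows.

### 5.2. Upper bound

Join a donor and a Mn ion if there is a bar between them. For $T\ge T_\rho$, this graph is dominated by one with independent edges, in which an edge of length $r$ is present with probability

$$\min\{1,\,2Se^{-2L(r-\rho)}\}.$$

A loop stays within one cluster. Given the bars, a loop in a cluster with at most $n$ ions is pinned with probability at most $2S\beta h_0n$. Hence $M$ is at most the probability that an ion added at the origin lies in an infinite cluster of the dominating graph.

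Take $\rho'>\rho$, and call an edge *long* if its length exceeds $\rho'$. Say that two donors are *bridged* if some ion is joined to both, with at least one long edge. The mean number of long edges at an ion, and the mean number of bridges at a donor, are at most

$$\kappa_L=CL^3e^{-2L(\rho'-\rho)}\to0 .$$

A path between different components of the balls of radius $\rho'$ must use a bridge. So if the origin is in an infinite cluster, one of three things happens:

- it has a long edge;
- it is covered by the unbounded component;
- it is covered by a bounded component that has a bridge.

The first probability is at most $\kappa_L$, and the second is $\theta(\rho')$. The third tends to zero as $L\to\infty$: first restrict the diameter of the component, then count bridges in a fixed ball. Taking $\rho'$ close to $\rho$ proves part 2.

If $\rho<\rho_c$, take $\rho'<\rho_c$, and let $\chi<\infty$ be the mean number of balls in the component of a given ball. An infinite cluster contains, for every $n$, a chain of $n+1$ distinct components joined by bridges through distinct ions. The connections inside different components use disjoint sets of donors.

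The Mecke formula and the van den Berg–Kesten inequality [9,12] bound the mean number of such chains from the origin by $C\chi(\chi\kappa_L)^n$. This tends to zero once $\chi\kappa_L<1$. Part 3 follows, and the Theorem is proved.

## 6. Conclusion

The quantum model of Eq. (1) is ferromagnetic at low donor density. Its magnetization is asymptotically the volume fraction of the infinite polaron cluster, and its Curie temperature obeys Eq. (2). The result concerns the infinite system with quantum spins, whereas the order found in Ref. [1] came from finite samples with classical or discrete spins.

The slow saturation seen in those simulations becomes a precise statement. Since $\theta(\rho)\le1-e^{-4\pi\rho^3/3}$, at any fixed fraction of $T_c$ the magnetization is asymptotically at most $1-e^{-4\pi\rho_c^3/3}\approx0.29$. It approaches saturation only on the scale of $\ln(J_0/T)$.

The proof does not determine the algebraic prefactor of $T_c$ proposed in Ref. [4], and it gives no numerical value for the donor density below which it applies. The positions are Poisson, as in Ref. [4], and are not restricted to lattice sites. As in Ref. [1], direct Mn–Mn exchange is omitted. Including it would frustrate the system and destroy the positivity of the loop weights used here.

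## References

1. R. N. Bhatt and X. Wan, *Int. J. Mod. Phys. C* **10**, 1459 (1999).
2. P. A. Wolff, R. N. Bhatt and A. C. Durst, *J. Appl. Phys.* **79**, 5196 (1996).
3. X. Wan and R. N. Bhatt, arXiv:cond-mat/0009161.
4. A. Kaminski and S. Das Sarma, *Phys. Rev. Lett.* **88**, 247202 (2002).
5. I. Ya. Korenblit, E. F. Shender and B. I. Shklovsky, *Phys. Lett. A* **46**, 275 (1973).
6. F. J. Dyson, E. H. Lieb and B. Simon, *J. Stat. Phys.* **18**, 335 (1978).
7. P. Dario and C. Garban, *Phase transitions for the XY model in non-uniformly elliptic and Poisson-Voronoi environments*, arXiv:2311.16546.
8. OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (24 September 2026); *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet*, preprint (5 October 2026), Sec. 2; github.com/openai/math.
9. R. Meester and R. Roy, *Continuum Percolation* (Cambridge, 1996), Chs. 2–3.
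10. C. D. Lorenz and R. M. Ziff, *J. Chem. Phys.* **114**, 3659 (2001).
11. M. Aizenman and B. Nachtergaele, *Commun. Math. Phys.* **164**, 17 (1994); B. Nachtergaele, in *Probability Theory and Mathematical Statistics*, ed. B. Grigelionis et al. (VSP, Utrecht, 1994).
12. G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge, 2017), Ch. 4.
13. H.-O. Georgii and T. Küneth, *J. Appl. Probab.* **34**, 868 (1997).
14. J. Borcea, P. Brändén and T. M. Liggett, *J. Amer. Math. Soc.* **22**, 521 (2009).
15. M. Dereziński, F. Liang and M. W. Mahoney, *Adv. Neural Inf. Process. Syst.* **33** (2020).
16. M. D. Penrose and A. Pisztora, *Adv. Appl. Probab.* **28**, 29 (1996); M. Penrose, *Random Geometric Graphs* (Oxford, 2003), Ch. 10.
17. E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, *Math. Stat. Learn.* **1**, 227 (2018).
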